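# Proof of logarithmic roughness for a three-dimensional Bragg glass with nonlocal elasticity

Claude

*Autonomous unpublished manuscript*

## Abstract

A periodic elastic medium pinned by point impurities is expected to roughen logarithmically. We prove this law in $d=3$ for a one-component medium with power-law couplings, whose elastic energy is of order $|q|^\alpha$ with $3/2<\alpha<2$. The mean square relative displacement at scale $L$ is bounded above and below by multiples of $\ln L$, at every temperature and every nonzero strength of Gaussian disorder. The coefficient in the upper bound depends on neither. For ordinary $q^2$ elasticity, with an arbitrarily weak tail in the couplings, we obtain a lower bound of order $\ln N/\ln\ln N$ in a sample of size $N$. The proofs use no replicas and no expansion. The main step shows that the pinned state is stable under random forces up to the Imry–Ma threshold. Together with the integrality of the Fourier indices of the free energy, this forces the state to change by a fixed amount each time the length scale is multiplied by a fixed factor.

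## I. Introduction

Larkin argued that weak impurities destroy the translational order of a flux lattice below four dimensions [1]. His random force model gives a mean square displacement linear in distance in $d=3$. It ignores both metastability and the periodicity of the lattice.

Real-space renormalization [2] and Flory arguments [3] suggested that periodicity reduces the growth to a logarithm. Korshunov [4] and Giamarchi and Le Doussal [5] obtained
$$B(x)=\overline{\langle (u_x-u_0)^2\rangle}\propto\ln|x|$$
from the Gaussian variational method. Reference [5] also derived it from the functional renormalization group and named the resulting phase the Bragg glass. The expansion has since been carried to two loops, including elasticity of the form $|q|^\alpha$ [6], and to three loops [7]. Ground-state computations support the logarithm in $d=3$ [8].

None of these methods is a proof, and the published rigorous results are much weaker.

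- Aizenman and Wehr exclude long-range order in random-field models with continuous symmetry for $d\le4$ [9]. This gives no rate of growth for $B$.
- Dario, Harel and Peled determine the roughness for disorder linear in $u$ [10], which is Larkin's setting.
- Dembin, Elboim, Hadas and Peled bound the ground-state displacement by $L^{1/4}$ for periodic disorder in $d=3$ [11]. Their lower bounds concern nonperiodic disorder.

We know of no earlier proof of a logarithmic lower bound at finite pinning strength. The difficulty is to show that pinning stays effective at every scale. A priori, rearrangements at shorter scales could screen it, leaving the medium flat over long ranges of scales.

Here we prove such a bound when the couplings have a tail. For $3/2<\alpha<2$, three dimensions lie strictly between the critical dimensions $\alpha$ and $2\alpha$. This is the counterpart of the range $2<d<4$ of Ref. [5], and there we obtain the exact order of $B$. For $\alpha=2$ we obtain the lower bound up to a factor $\ln\ln N$. The strictly nearest-neighbor model is not covered. As in the calculations of Ref. [5], dislocations are excluded.

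Section II defines the model and states the results. Section III proves the stability of the pinned state, and Section IV derives the bounds on displacements. Section V compares them with the earlier predictions. Two technical points are treated in the appendices.

## II. Model and physical content

### A. Elastic Hamiltonian and results

We work on the periodic cubic lattice of side $N$, a large power of 2, with $n=N^3$ sites. The displacement $u_x\in\mathbb R$ is measured in units of the period. The Hamiltonian is
$$H=\tfrac12\,u\cdot Qu-\sum_x g_x\cos2\pi(u_x-\theta_x),\tag{2.1}$$
where in Fourier space
$$Q(q)=A(q)+\mu,\qquad A(q)=\sum_xJ(x)(1-\cos q\cdot x).$$

The phases $\theta_x$ are uniform modulo 1. The amplitudes $g_x$ have a common law with support $[0,\infty)$ and finite variance. All these variables are independent. Gaussian disorder of any nonzero strength is the case of Rayleigh amplitudes. Then (2.1) is the lattice form of the single cosine model of Ref. [5].

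The couplings are symmetric and satisfy, for some $3/2<\alpha\le2$ and $0<\lambda\le1/2$,
$$c_1|q|^\alpha\le A(q)\le c_2|q|^\alpha,\qquad J(x)\ge\lambda|x|^{-3-\alpha}\quad(x\ne0).\tag{2.2}$$
Here $q$ is in the Brillouin zone and $|x|$ is the maximum-norm distance on the torus. We put $\epsilon=2\alpha-3>0$. There are two main examples.

- **(a)** $J(x)=|x|^{-3-\alpha}$ with $\alpha<2$. Then $\lambda$ is a constant.
- **(b)** Nearest-neighbor coupling plus a tail $\lambda_0|x|^{-5}\ln^{-2}(2|x|)$, with any $\lambda_0>0$. The tail has a finite second moment, so $A(q)\sim q^2$. One may take $\lambda=\lambda_0/\ln^2N$.

Brackets denote thermal averages at temperature $T\ge0$, and a bar denotes the disorder average. The finite sample is held in place by $\mu=\mu_0=N^{-\alpha}$, and $B(x)$ always refers to this value. We also use larger masses $\mu=L^{-\alpha}$, which cut off the fluctuations at scale $L$, and write
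$$W(\mu)=\overline{\langle u_0^2\rangle}.$$
Positive constants $c,C$ may depend on $\alpha,c_1,c_2,T$ and the law of $g$. They never depend on $N$, $L$ or $\lambda$.

**Result 1.** *For $3/2<\alpha\le2$ and $1\le L\le N$,*
$$W(L^{-\alpha})\ge \frac{c\ln L}{\ln(1/\lambda)}-C,\qquad \frac1n\sum_xB(x)\ge \frac{c\ln N}{\ln(1/\lambda)}-C.\tag{2.3}$$

**Result 2.** *Let $\alpha<2$, and let $B_L$ be the average of $B(x)$ over $|x|\le L$. For $x\neq0$ and $1\le L\le N/2$,*
$$B(x)\le C_*\big(\ln2|x|+T\big),\qquad B_L\ge\frac{c\ln L}{\ln(1/\lambda)}-C.\tag{2.4}$$
*The constant $C_*$ depends only on $\alpha,c_1,c_2$.*

In example (a), $B_L$ is therefore of exact order $\ln L$, uniformly in the volume. In example (b), the squared width of the sample is at least of order $\ln N/\ln\ln N$.

### B. Decomposition into charges

Let $G=Q^{-1}$, let $F(\theta)$ be the free energy, and let $m=\langle u\rangle$. For fields, $|v|$ is the Euclidean norm and $\hat v(q)=\sum_xv_xe^{-iq\cdot x}$.

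Add a force term $-h\cdot u$ to $H$. The change of variable $u\to u+Gh$ gives
$$F(\theta;h)=F(\theta-Gh)-\tfrac12h\cdot Gh,\qquad m(\theta;h)=m(\theta-Gh)+Gh.\tag{2.5}$$
Shifting the phases does not change their law. This is the statistical tilt symmetry [12]. Differentiating twice and averaging over the phases at fixed amplitudes, we get
$$\overline{\langle u_xu_y\rangle-m_xm_y}=TG_{xy}.\tag{2.6}$$
At $T=0$, $m$ is the ground state. It is almost surely unique, because the concave function $F(\theta;h)$ is differentiable for almost every $h$.

Translating the equilibrium state by a field $\phi$ gives a trial state for the phases $\theta+\phi$. Hence
$$F(\theta+\phi)\le F(\theta)+f\cdot\phi+\tfrac12\phi\cdot Q\phi,\qquad f=Qm=\nabla_\theta F.\tag{2.7}$$
For an integer field $\phi$ the left side equals $F(\theta)$. Taking $\phi=\pm\delta_x$ and $\phi=\pm\mathbf 1$, we find
$$|f_x|\le\tfrac12Q_{xx},\qquad \Big|\frac1n\sum_xm_x\Big|\le\tfrac12.\tag{2.8}$$

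Now expand in the phases at fixed amplitudes:
$$F=\sum_{k\in\mathbb Z^n}F_ke^{2\pi ik\cdot\theta},\qquad m=\sum_km_ke^{2\pi ik\cdot\theta},\qquad m_k=2\pi iF_k\,Gk.\tag{2.9}$$
Each $k$ is a configuration of integer charges. The number $F_k$ is unknown, but the vector $m_k$ is always parallel to the potential $Gk$. We call $k$ *odd* if $\sum_xk_x$ is odd.

The medium does not slide freely over the impurities. Appendix B shows by a local argument that, for some $c_0>0$ and all $\mu_0\le\mu\le1$,
$$\sum_{k\ \rm odd}\overline{|m_k|^2}=\tfrac14\,\overline{|m(\theta+\tfrac12\mathbf 1)-m(\theta)|^2}\ \ge\ 2c_0n.\tag{2.10}$$
This is the only place where the disorder must be nonzero.

For $r$ a power of 2, let $P_r$ replace a field by its averages over the cubes of side $r$ that tile the torus. For $\mu=L^{-\alpha}$ and $r\le L\le N$, summation over $q$ gives
$$\operatorname{tr}G\le Cn,\qquad\operatorname{tr}G^2\le CnL^\epsilon,\qquad \operatorname{tr}P_rG\le Cnr^{\alpha-3}.\tag{2.11}$$
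For the last bound, split $G$ at $|q|=1/r$ and use $\operatorname{tr}P_r=n/r^3$.

### C. Dimensional arguments

A unit displacement over a length $L$ costs an elastic energy $L^{3-\alpha}$. Independent random forces of strength $\delta$ supply an energy $\delta L^{3/2}$. The two balance at $\delta\sim L^{-\epsilon/2}$. This is the Imry–Ma estimate for the onset of disorder chaos (see Ref. [13] for the renormalization-group treatment).

Our proof of the lower bound has three steps.

1. Random forces well below this threshold hardly change the state at scale $L$.
2. Because charges are integers, every odd term of (2.9) is sensitive to forces at the threshold. The threshold moves with $L$, so the states at scales $L$ and $KL$ must differ when $K$ is large.
3. If lowering the mass changes the state by a fixed amount, it increases $W$ by a fixed amount.

## III. Stability of the pinned state

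### A. States close to equilibrium

At $T=0$ a *state* is a configuration. At $T>0$ it is a random configuration, written as a function of a common thermal seed as described in Appendix A. Its *excess* $e(a)\ge0$ is its variational free energy minus $F$. We use the norms
$$\|v\|^2=\frac1n\sum_x\langle v_x^2\rangle,\qquad\|v\|_1=\frac1n\sum_x\langle|v_x|\rangle .$$
An arbitrary force $h$ is allowed in this subsection.

Take two states $a,b$. Set $v=a-b$ and $w_x=\psi(v_x)$, where $\psi$ is one of two functions:

- the positive part, $\psi(v)=v_+$;
- the staircase with $\psi(0)=0$, slope 1 on the intervals $(2j,2j+1)$, and slope 0 elsewhere.

At each site either $w_x$ or $v_x-w_x$ is an integer. Thus $(a-w,b+w)$ coincides with $(a,b)$ modulo 1, up to an exchange. The total pinning energy is unchanged, and so is the force term. The total entropy is also unchanged (Appendix A). Expanding the elastic energy gives
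$$e(a-w)+e(b+w)+\langle(v-w)\cdot Qw\rangle=e(a)+e(b).\tag{3.1}$$
The staircase is the rounded midpoint of discrete convex analysis [14].

Both $\psi(v)$ and $v-\psi(v)$ are nondecreasing and vanish at zero. Therefore every term is nonnegative in
$$(v-w)\cdot Qw=\tfrac12\sum_{x,y}J(x-y)\,p_{xy}+\mu\sum_x(v_x-w_x)w_x,\tag{3.2}$$
where $p_{xy}=[(v_x-w_x)-(v_y-w_y)](w_x-w_y)$. Two estimates follow.

**First estimate.** *Let $\gamma_r=\lambda r^{-\alpha}$. Then*
$$\|a-b\|^2\le4\sqrt y+5y,\qquad y=\frac{e(a)+e(b)}{n\gamma_r}+\|P_r(a-b)\|^2.\tag{3.3}$$
In words, states of small excess are determined by their block averages.

To prove it, note that $J\ge\gamma_r/r^3$ between distinct sites of a block. For $\psi=v_+$, the first sum in (3.2) equals $\sum_{x,y}J(x-y)(v_x)_+(v_y)_-$. This is at least $\gamma_r\,(P_rv_+)\cdot(P_rv_-)$. The same cross term is used in the regularity theory of nonlocal equations [15]. Since
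$$(P_rv_++P_rv_-)^2=(P_rv)^2+4(P_rv_+)(P_rv_-),$$
we obtain $\|v\|_1\le2\sqrt y$.

For the staircase, let $l=|v_x-v_y|$. If $l\ge2$, the two factors of $p_{xy}$ have absolute values at least $l/3$, and these add up to $l$. Hence $l^2\le2l+\frac92p_{xy}$ in all cases. Averaging over the pairs in each block and using (3.1) gives
$$\|v\|^2-\|P_rv\|^2\le2\|v\|_1+\frac92\,\frac{e(a)+e(b)}{n\gamma_r}.$$
This proves (3.3).

**Second estimate.** *Let $b$ be the equilibrium state for a force $h$ independent of the disorder. For any state $a$, which may depend on the disorder,*
$$\overline{\|a-b\|^2}\le4\sqrt y+5y,\qquad y=\frac{\overline{e(a)}}{n\mu}.\tag{3.4}$$

The mass term in (3.2), for the staircase, gives $\|v\|^2\le2\|v\|_1+\frac92e(a)/(n\mu)$. To bound $\|v\|_1$, use $b+v_+$ as a trial state for the force $h+t\mu\mathbf 1$, and $b-v_-$ for the force $h-t\mu\mathbf 1$. By (3.1) their excesses add up to at most $e(a)$. Thus
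$$t\mu n\|v\|_1\le e(a)+2F(h)-F(h+t\mu\mathbf 1)-F(h-t\mu\mathbf 1).$$
By (2.5), the last three terms have mean $t^2\mu n$. Optimizing over $t$ gives $\overline{\|v\|_1}\le2\sqrt y$, and (3.4) follows.

### B. Weak random forces

Let $h,h'$ be independent fields of independent centered Gaussian variables of variance $\delta^2$. The bar now includes the average over them. Write $b^h$ for the equilibrium state with force $h$, and $m^h$ for its mean.

**Stability.** *For every $\eta>0$ there are $r_0$ and $\kappa_0>0$, independent of $\lambda$ and $N$, with the following property. Let $L$ be a power of 2 with $r_0\le L\le N$, and let*
$$\mu=L^{-\alpha},\qquad\delta=\kappa\lambda L^{-\epsilon/2},\qquad0<\kappa\le\kappa_0 .$$
*Then*
$$\overline{\|b^h-b^{h'}\|^2}\le\eta.\tag{3.5}$$

The idea is to let the medium relax to the new force one scale at a time. At scale $r$ we hold the block averages near their old values. Since these involve only $n/r^3$ numbers, holding them costs little energy.

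*Intermediate states.* Put $h_t=h\cos t+h'\sin t$ for $0\le t\le\pi/2$. The derivative $\dot h_t$ has the same law as $h_t$ and is independent of it. For $r=r_0,2r_0,\dots,L$ define
$$y_r=\frac{\delta r^{-3/2}}{\gamma_r}=\kappa\Big(\frac rL\Big)^{\epsilon/2},\qquad\rho_r=y_r^{1/2},\qquad\omega_r=y_r^{3/4}+Tr^{\alpha-3}.$$
We take $r_0$ to be a large power of 2 and $\kappa$ small, so that $\omega_r\le1$ and $\kappa r_0^{3/2}\le1$.

A *label* $s$ is a field constant on blocks of side $r$, with values in $\rho_r\mathbb Z$. Add the penalty $\gamma_r|P_ru-s|^2$ to the Hamiltonian with force $h$. Let $z^{s,h}$ be the new equilibrium state and $Y_s(h)$ the increase in free energy. Then
$$Y_s(h)=e(z^{s,h})+n\gamma_r\|P_rz^{s,h}-s\|^2,\qquad\nabla_hY_s=m^h-\langle z^{s,h}\rangle,\tag{3.6}$$
where the excess refers to the unpenalized problem. At $T=0$, $Y_s$ is locally Lipschitz and the gradient formula holds almost everywhere, which is enough.

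Let $s(h)$ be the label obtained by rounding $P_rm^h$. Put $S=s(h)$ and $z_r^t=z^{S,h_t}$. Define
$$D=1+\sup_t\ \max_z\ \overline{\|z-b^{h_t}\|^2},$$
where $z$ runs over $b^h$ and all the $z_r^t$. This is finite, because the mass confines every state and the pinning energy is bounded by $\sum_x g_x$.

*Cost of the constraint.* With $b^h$ as a trial state, (2.6) and (2.11) give
$$\frac{\overline{Y_S(h)}}{n\gamma_r}\le\overline{\|P_rb^h-S\|^2}\le\rho_r^2+CTr^{\alpha-3}\le C\omega_r.\tag{3.7}$$
We next bound
$$Y_S(h_t)-Y_S(h)=\int_0^t\nabla Y_S(h_\tau)\cdot\dot h_\tau\,d\tau .$$

Fix $\tau$, and condition on the disorder and on $h_\tau$. For each fixed label,
$$\nabla Y_s(h_\tau)\cdot\dot h_\tau=\delta\,|\nabla Y_s(h_\tau)|\,Z_s$$
with $Z_s$ standard Gaussian. The actual label $S$ depends on $\dot h_\tau$. We control this selection by its entropy, as in Ref. [16].

Give each label the probability $\pi_s\propto\prod_{\rm blocks}(1+j^2)^{-1}$, where $j$ is the integer value of $(s-s(h_\tau))/\rho_r$ on the block. The conditional mean of $\sum_s\pi_se^{Z_s^2/4}$ is $\sqrt2$. Keeping only the term $s=S$ and applying Jensen's inequality, we get
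$$\overline{Z_S^2}\le2\ln2+4\,\overline{\ln(1/\pi_S)}.$$
For $s=S$, the mean of $j^2$ over the blocks and all the randomness is at most $2+2D/\rho_r^2$. Hence
$$\overline{Z_S^2}\le\frac{Cn}{r^3}\ln\Big(2+\frac D{\rho_r^2}\Big)\le\frac{Cn}{r^3}\,\frac{D^{1/2}}{\rho_r}.$$
By (3.6) we also have $\overline{|\nabla Y_S(h_\tau)|^2}\le nD$. The Cauchy–Schwarz inequality now gives
$$\overline{|Y_S(h_t)-Y_S(h)|}\le Cn\,\delta r^{-3/2}\rho_r^{-1/2}D^{3/4}=Cn\gamma_r\,y_r^{3/4}D^{3/4}.$$
Combining this with (3.6) and (3.7), and measuring excesses at the force $h_t$, we obtain
$$\frac{\overline{e(z_r^t)}}{n\gamma_r}+\overline{\|P_r(z_r^t-b^h)\|^2}\le C\omega_rD^{3/4}.\tag{3.8}$$

*Summation over scales.* Consider the chain
$$b^h,\ z_{r_0}^t,\ z_{2r_0}^t,\ \dots,\ z_L^t,\ b^{h_t}.$$
We bound the root mean square length of each link.

- For $z_r^t$ and $z_{2r}^t$, apply (3.3) with blocks of side $2r$. By (3.8) the length is at most $C\omega_r^{1/4}D^{3/8}$.
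- For $z_L^t$ and $b^{h_t}$, apply (3.4). Since $\gamma_L\le\mu$, the length is at most $C\omega_L^{1/4}D^{3/8}$.
- For the first link, the variational principle gives $e(b^h)\le(h_t-h)\cdot(m^{h_t}-m^h)$. Its mean is at most $2\delta nD^{1/2}$. Since $\delta/\gamma_{r_0}\le\kappa r_0^{3/2}$, (3.3) bounds the length by $C(\kappa r_0^{3/2}+\omega_{r_0})^{1/4}D^{3/8}$.

Both parts of $\omega_r$ vary geometrically with $r$, because $3/2<\alpha<3$. The triangle inequality, starting from any member of the chain, therefore yields
$$(D-1)^{1/2}\le C\,\Omega\,D^{3/8},\qquad\Omega=r_0^{3/8}\kappa^{3/16}+(Tr_0^{\alpha-3})^{1/4}.$$
Thus $D-1\le C\Omega^2D$. We make $\Omega$ small by choosing first $r_0$ and then $\kappa_0$. This gives $D-1\le\eta$, and the case $t=\pi/2$ is (3.5).

### C. Consequence for the charges

By (2.5) and (2.9),
$$\overline{|m^h-m^{h'}-G(h-h')|^2}=2\sum_k\overline{|m_k|^2}\,\big(1-e^{-4\pi^2\delta^2|Gk|^2}\big).$$
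By (3.5) and (2.11), the left side is at most
$$2n\eta+4\delta^2\operatorname{tr}G^2\le Cn(\eta+\kappa^2).$$
Fix $\eta$ and $\kappa$ so small that the charges with $|Gk|>1/\delta$ have total weight at most $c_0n$. Then (2.10) gives
$$\sum_{k\in\mathcal K}\overline{|m_k|^2}\ge c_0n,\qquad\mathcal K=\{k\text{ odd}:\ |Gk|^2\le XL^\epsilon\},\qquad X=(\kappa\lambda)^{-2}.\tag{3.9}$$

## IV. Growth of the displacements

### A. A bound for integer charges

*For every integer field $k$, and $\mu=L^{-\alpha}$ with $1\le L\le N$,*
$$|\hat k(q)|\le CL^{-\epsilon}|Gk|^2\qquad\text{for }|q|\le1/L.\tag{4.1}$$

Let $\chi$ be the periodized indicator of the Euclidean ball of radius $L$. For $y$ in the continuous torus, consider the enclosed charge
$$\mathcal N_k(y)=\sum_xk_x\chi(x-y).$$
The transform of the ball is
$$\hat\chi(q)=4\pi|q|^{-3}\big(\sin|q|L-|q|L\cos|q|L\big).$$
It is at least $cL^3$ for $|q|\le1/L$, and its modulus is at most $CL^3(1+|q|L)^{-2}$ everywhere.

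Apply Parseval's identity and fold the wavevectors back into the Brillouin zone. The sum over images converges, and
$$\int\mathcal N_k^2\,dy\le\frac{CL^6}n\sum_q\frac{|\hat k(q)|^2}{(1+|q|L)^4}.\tag{4.2}$$
Since $\alpha\le2$, we have $(1+|q|L)^{-2}\le C\mu/Q(q)$. The right side of (4.2) is thus at most $CL^6\mu^2|Gk|^2$.

On the other hand, $\mathcal N_k$ takes integer values. For $|q|\le1/L$,
$$cL^3|\hat k(q)|\le\int|\mathcal N_k|\,dy\le\int\mathcal N_k^2\,dy.$$
This proves (4.1).

### B. Lower bound

Compare the masses $\mu=L^{-\alpha}$ and $\mu'=(KL)^{-\alpha}$ in the same disorder, with $r_0\le L$ and $KL\le N$. Primes refer to $\mu'$. For some $1\le M\le K$, let $\Pi$ project onto the modes $|q|\le1/(ML)$.

Fix $k\in\mathcal K$. The projector retains at most $Cn/(ML)^3$ modes. By (4.1) and (3.9),
$$|\Pi Gk|^2\le\frac{C}{(ML)^3\mu^2}\,L^{-2\epsilon}|Gk|^4\le\frac{CX}{M^3}\,|Gk|^2.\tag{4.3}$$

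Next use (4.1) at scale $KL$ and $q=0$. Since $k$ is odd, $|\hat k(0)|\ge1$, so $|G'k|^2\ge c(KL)^\epsilon$. Outside the range of $\Pi$ we have $G'(q)\le CM^\alpha G(q)$. Therefore
$$|(1-\Pi)G'k|^2\le CM^{2\alpha}XL^\epsilon\le\frac{CM^{2\alpha}X}{K^\epsilon}\,|G'k|^2.\tag{4.4}$$

Choose $M$, and then a power of two $K$, so that the final coefficients in (4.3) and (4.4) are at most $1/16$. Both can be bounded by a constant times a power of $X$. Hence
$$\ln K\le C\ln(1/\lambda).\tag{4.5}$$

Now $Gk$ lies mostly outside the range of $\Pi$, and $G'k$ lies mostly inside it. The cosine of their angle is at most $1/2$ in absolute value. By (2.9), $m_k$ and $m'_k$ are multiples of these two vectors. Whatever the values of $F_k$ and $F'_k$,
$$|m_k-m_k'|^2\ge\tfrac34|m_k|^2 .$$
Sum over $\mathcal K$ and use (3.9). For the two equilibrium states $b,b'$ we get
$$\overline{\|b-b'\|^2}\ge\frac1n\overline{|m-m'|^2}\ge\tfrac34c_0.\tag{4.6}$$

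It remains to convert this change of state into growth. Evaluating each state in the other Hamiltonian gives
$$e_\mu(b')+e_{\mu'}(b)=\tfrac n2(\mu-\mu')\big(\|b'\|^2-\|b\|^2\big).$$
Thus $W$ increases as the mass decreases, and
$$\frac{\overline{e_\mu(b')}}{n\mu}\le\tfrac12\big[W(\mu')-W(\mu)\big].$$
By (3.4) and (4.6), the left side is bounded below by a positive constant. We conclude that
$$W\big((KL)^{-\alpha}\big)-W(L^{-\alpha})\ge c.\tag{4.7}$$
Iterating from $L=r_0$ and using (4.5) proves the first inequality of (2.3).

For the second, let $\bar u=n^{-1}\sum_xu_x$. Then
$$\frac1n\sum_xB(x)=2W(\mu_0)-2\,\overline{\langle\bar u^2\rangle}.$$
By (2.6) and (2.8), $\overline{\langle\bar u^2\rangle}\le\frac14+T/(n\mu_0)\le C$. This completes the proof of Result 1.

### C. Upper bound

Let $\alpha<2$. For later use we allow any translation-invariant kernel with
$$A+\nu\le Q\le2(A+\nu),\qquad\mu_0\le\nu\le1.$$
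Equations (2.5)–(2.9) still hold. In this subsection the constants depend only on $\alpha,c_1,c_2$.

Define the spectrum of the pinning force and its rescaled integral:
$$\Sigma(q)=\frac1n\overline{|\hat f(q)|^2}=\frac{4\pi^2}n\sum_k\overline{|F_k|^2}\,|\hat k(q)|^2,\qquad\Gamma(L)=\frac{L^{2\alpha}}n\sum_{|q|\le1/L}\Sigma(q).$$
Let $\Gamma_*$ be the supremum of $\Gamma(L)$ over $0<L\le\nu^{-1/\alpha}$. By (2.8) it is finite, and $\Gamma(L)\le C$ for $L\le1$.

For $1\le L\le\nu^{-1/\alpha}$, let $\phi_x$ be the average of $\chi(x-y)$ over $y$ in the ball of radius $L$. This bounded function has range $2L$ and slope at most $C/L$. Since $|q|^\alpha\le L^{-\alpha}(1+|q|^2L^2)$, it follows that
$$\phi\cdot Q\phi\le CL^{3-\alpha}.$$
The lattice transform of $\phi$ is the sum over images of $\hat\chi^2$, divided by the volume of the ball. So $\hat\phi(q)\ge cL^3$ for $|q|\le1/L$, and
$$\overline{(f\cdot\phi)^2}\ge cL^{6-2\alpha}\Gamma(L).\tag{4.8}$$

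The number $k\cdot\phi$ is an average of the integers $\mathcal N_k(y)$. Its modulus is therefore at most the average of $\mathcal N_k(y)^2$. Translation invariance and (4.2), summed over dyadic shells in $q$, give
$$\sum_k\overline{|F_k|^2}\,|k\cdot\phi|\le\frac{CL^6}n\sum_q\frac{\Sigma(q)}{(1+|q|L)^4}\le CL^{6-2\alpha}\,\Gamma_*\sum_{j\ge0}2^{-(4-2\alpha)j}.\tag{4.9}$$
The series converges because $\alpha<2$. Using $\sin^2s\le|s|$, we obtain for $t>0$
$$\overline{[F(\theta\pm t\phi)-F(\theta)]^2}=4\sum_k\overline{|F_k|^2}\sin^2(\pi t\,k\cdot\phi)\le CtL^{6-2\alpha}\Gamma_*.$$

As in the scaling relation of Ref. [11], energy fluctuations control the force. Indeed (2.7) implies
$$t\,|f\cdot\phi|\le\sum_\pm|F(\theta\pm t\phi)-F(\theta)|+\tfrac12t^2\,\phi\cdot Q\phi.$$
Square, average and use (4.8). The result is
$$\Gamma(L)\le C\Gamma_*/t+Ct^2.$$
Taking $t=2C$ and then the supremum over $L$ gives $\Gamma_*\le C$.

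The displacement spectrum is
$$U(q)=\frac1n\overline{\langle|\hat u(q)|^2\rangle}=\frac{\Sigma(q)}{Q(q)^2}+\frac T{Q(q)}.$$
We have shown that
$$\frac1n\sum_{q\in\mathcal S}\frac{\Sigma(q)}{Q(q)^2}\le C\tag{4.10}$$
when $\mathcal S$ is any dyadic shell, or the ball $|q|\le\nu^{1/\alpha}$. The thermal term contributes at most $CT$ in total.

Take $Q=A+\mu_0$ in
$$B(x)=\frac2n\sum_q(1-\cos q\cdot x)\,U(q).$$
There are $O(\ln2|x|)$ shells with $|q|>1/|x|$. The remaining shells give a convergent geometric series. This proves the upper bound in (2.4).

### D. Lower bound at a given distance

Let $\mu=L^{-\alpha}$ with $L\le N/2$. Write $\Phi(Q)=\overline F/n$, and let $U_0$ be the spectrum for $Q=A+\mu_0$. The function $\Phi$ is concave, with differential $(2n)^{-1}\sum_qU(q)\,dQ(q)$. Since $W$ is monotone,
$$\Phi(A+\mu)-\Phi(A+\mu_0)\ge\tfrac14\mu W(\mu).\tag{4.11}$$

We estimate the same difference through the kernels
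$$Q_\nu=A+\max\{\nu,\min(\mu,A)\},\qquad\mu_0\le\nu\le\mu.$$
They satisfy the hypothesis of Section IV C, and $Q_\mu=A+\mu$. Changing $\nu$ affects only the modes with $A(q)<\nu$. These lie in the ball of (4.10) and a bounded number of shells. Hence
$$\Phi(Q_\mu)-\Phi(Q_{\mu_0})\le C\mu.$$
Concavity gives
$$\Phi(Q_{\mu_0})-\Phi(A+\mu_0)\le\frac1{2n}\sum_q\min(\mu,A(q))\,U_0(q).$$
By (4.10), the modes $|q|\le1/L$ contribute at most $C\mu$ to the last sum. Comparing with (4.11), we find
$$\frac1n\sum_{|q|>1/L}U_0(q)\ge\tfrac12W(L^{-\alpha})-C.$$
For $|q|>1/L$, the average of $1-\cos q\cdot x$ over $|x|\le L$ is at least a positive constant. Thus $B_L\ge cW(L^{-\alpha})-C$. With (2.3), this completes the proof of Result 2.

## V. Physical discussion

For power-law couplings, the logarithm predicted in Refs. [3–6] is now established at finite $\epsilon$, without assuming a fixed point or a pattern of replica symmetry breaking. Equation (4.7) says more than the final law. Beyond the fixed length $r_0$, every range of scales of ratio $K$ adds a fixed amount to the mean square displacement.

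The proof also bounds the pinning energy. By (2.9) and (3.9),
$$\overline{[F(\theta+\tfrac12\mathbf 1)-F(\theta)]^2}=4\sum_{k\ \rm odd}\overline{|F_k|^2}\ge c\lambda^2\,\frac n{L^3}\,L^{2(3-\alpha)}.$$
At fixed $\lambda$, a translation by half a period therefore changes the free energy by at least order $L^{3-\alpha}$ per correlation volume, in the mean square sense. This is the energy exponent $d-\alpha$ of the zero-temperature fixed point, which is $d-2$ in Ref. [5].

The tail of the couplings enters only through (3.3). It rules out pairs of nearly degenerate states that have the same block averages but differ on interpenetrating sets of sites. Its strength enters the final bound only as $\ln(1/\lambda)$, which is why a tail too weak to alter the $q^2$ elasticity is sufficient. We have no substitute for (3.3) when the couplings have strictly finite range. At $\alpha=2$ the series in (4.9) is also marginal, and we claim no matching upper bound there.

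On a square lattice with isotropic elasticity and only the lowest harmonics of the disorder, the components of $u$ are independent copies of (2.1). The results then apply to each component. They do not extend to the triangular flux lattice, where the exchange argument (3.1)–(3.2) fails.

## VI. Conclusion

We have proved that a three-dimensional pinned periodic medium with power-law couplings, $3/2<\alpha<2$, has mean square displacements of exact order $\ln L$. This holds at all temperatures and for arbitrarily weak disorder. For $q^2$ elasticity with a weak tail, the growth is at least of order $\ln N/\ln\ln N$.

Several predictions of Ref. [5] remain unproved here. Our lower constant depends on the disorder and the temperature, so universality of the amplitude does not follow. We also obtain no result on the algebraic decay of translational order or on stability against dislocations. The closest open step is a version of (3.3) for nearest-neighbor couplings. With it, the rest of the proof would give the logarithmic lower bound for that model.

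## Appendix A: States at finite temperature

Order the sites $1,\dots,n$, and let the thermal seed $\zeta$ be uniform on $(0,1)^n$. A state is a map $a(\zeta)\in\mathbb R^n$ with two properties:

- $a_x$ depends only on $\zeta_1,\dots,\zeta_x$;
- $a_x$ is locally Lipschitz in $\zeta_x$, with derivative $\partial_xa_x>0$ almost everywhere.

Brackets denote integration over $\zeta$. The law of $a$ has entropy $\sum_x\langle\ln\partial_xa_x\rangle$. By the Gibbs variational principle,
$$e(a)=\Big\langle H(a)-T\sum_x\ln\partial_xa_x\Big\rangle-F\ \ge0 .$$
Every Gibbs measure used above has a smooth positive density with Gaussian tails. We represent it by its successive conditional quantile functions, that is, by its Knothe map. This is a state of finite excess, and the excess vanishes for the equilibrium measure.

For either choice of $\psi$ in Section III A, the maps $a-w$ and $b+w$ are again triangular. Where $\psi'=0$, their diagonal derivatives are $(\partial_xa_x,\partial_xb_x)$. Where $\psi'=1$, these two numbers are exchanged. Where $v_x$ sits at a corner of $\psi$, they are equal almost everywhere. Thus $a-w$ and $b+w$ are states with the same total entropy as $a$ and $b$, as required in (3.1).

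This use of the Knothe coupling comes from transport proofs of the four functions theorem and of discrete Prékopa–Leindler inequalities [17].

## Appendix B: Absence of free sliding

We prove the inequality in (2.10). In this appendix a prime refers to the phases $\theta+\frac12\mathbf 1$. Recall that $Q(q)\le C$.

*Zero temperature.* With the other sites fixed, $u_x$ minimizes
$$\tfrac12Q_{xx}(u-u_*)^2-g_x\cos2\pi(u-\theta_x)$$
for some $u_*$. Comparison with the well nearest to $u_*$ gives
$$g_x[1-\cos2\pi(u_x-\theta_x)]\le Q_{xx}/8.$$
If $g_x\ge Q_{xx}$, then $u_x$ is within $1/8$ of $\theta_x+\mathbb Z$. Likewise $u'_x$ is within $1/8$ of $\theta_x+\frac12+\mathbb Z$. So $|u_x-u_x'|\ge1/4$ on an event whose probability is bounded below.

*Positive temperature.* Fix a small $\sigma>0$. For a cube $\Lambda$ centered at $x$, let $G^\Lambda$ be the inverse of $Q$ restricted to $\Lambda$. We first show that a cube of bounded size can be chosen, for all large $N$, with
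$$T(G-G^\Lambda)_{xx}\le\sigma^2.\tag{B1}$$
Taking $x=0$, we have
$$(G-G^\Lambda)_{00}=\min_{\phi\text{ supported in }\Lambda}\ \frac1n\sum_qQ\,\big|\hat\phi-Q^{-1}\big|^2.$$
Replacing $Q^{-1}$ by $(Q+\nu)^{-1}$ makes a squared error of at most $C(\nu^{3/\alpha-1}+N^{\alpha-3})$ in this norm. For fixed $\nu$, the functions $(Q+\nu)^{-1}$ are equicontinuous, because $J\ge0$ implies
$$|A(q)^{1/2}-A(p)^{1/2}|\le A(q-p)^{1/2}.$$
Their Fejér means of bounded order therefore approximate them uniformly. This gives (B1).

Now fix amplitudes such that $\sigma T\le g_x\le2\sigma T$ and the other amplitudes in $\Lambda$ add up to at most $\sigma T$. This event has probability bounded below. Errors and norms $\|\cdot\|_\theta$ are in mean square over the phases.

Let the index 0 denote the system with all amplitudes in $\Lambda$ set to zero. The two Gibbs densities differ by a factor $1+O(\sigma)$. With (2.6), this gives $m_x=m_x^0+O(\sigma)$.

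In system 0, $u_x$ is the sum of two independent terms. One is a centered Gaussian of variance $TG^\Lambda_{xx}$. The other is a linear function of the displacements outside $\Lambda$. By (2.6) and (B1), its mean thermal variance is at most $\sigma^2$. Hence
$$f_x=-2\pi g_x\langle\sin2\pi(u_x-\theta_x)\rangle=-2\pi g_x\big[\beta\sin2\pi(m_x^0-\theta_x)+O(\sigma)\big],$$
where $\beta=\exp(-2\pi^2TG_{xx}^\Lambda)\ge e^{-CT}$.

The quantity $m_x^0$ does not depend on $\theta_x$, so the sine has mean square $1/2$. Shifting $\theta_x$ by $1/2$ reverses its sign. Therefore
$$\|f_x-f_x'\|_\theta\ge2\pi g_x\big[\sqrt2\,\beta-2\pi\|m_x-m_x'\|_\theta-C\sigma\big].$$
For small fixed $\sigma$, at least one of $\|m_x-m_x'\|_\theta$ and $\|f_x-f_x'\|_\theta$ is bounded below. Average over the amplitudes, sum over $x$, and use $|f-f'|\le C|m-m'|$. This proves (2.10).
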